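\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\norm}[1]{\Vert#1\Vert_L}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{On uniquely ergodic Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37B05; Secondary 22F10, 43A07, 54E52}
\keywords{Baire 1 function, comeagre orbit, group extension, stationary
measure, unique ergodicity, universal minimal flow}

\begin{abstract}
A Polish group $G$ is \emph{uniquely ergodic} if each of its minimal flows
carries exactly one invariant probability measure. Jahel and Zucker showed
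that this property passes to group extensions when the kernel and the
quotient have metrizable universal minimal flows. We prove that it passes to
all extensions, and that the universal minimal flow $M(G)$ of a uniquely
ergodic Polish group always has a comeagre orbit. Both results come from a
dichotomy for the simplex of invariant measures on $M(G)$, when $G$ is
amenable, and for the simplex of stationary measures of any random walk on
any Polish group. Either the simplex is metrizable and its members are
concentrated on the points of equicontinuity of the Lipschitz functions, or
it has $2^{\cc}$ extreme points.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a Polish group. A \emph{flow} is a nonempty compact Hausdorff
space $X$ with a continuous action of $G$. By a \emph{measure} on $X$ we mean
a regular Borel probability measure, and the set $P(X)$ of measures carries
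the weak$^*$ topology. Every minimal flow is a factor of the \emph{universal
minimal flow} $M(G)$. The group is \emph{amenable} if every flow has an
invariant measure. Following Angel, Kechris and Lyons \cite{AKL}, it is
\emph{uniquely ergodic} if every minimal flow has exactly one; it is enough
to ask this of $M(G)$. Compact groups and extremely amenable groups are
uniquely ergodic. So are the infinite symmetric group \cite{GW} and the
automorphism group of the random graph \cite{AKL}. In contrast, Weiss
\cite{W} showed that no infinite countable group is uniquely ergodic, and
Jahel and Zucker \cite{JZ2} extended this to all non-compact locally compact
Polish groups.

In the positive examples just mentioned $M(G)$ is metrizable, and this has
strong consequences. Ben Yaacov, Melleray and Tsankov \cite{BMT} proved that
a metrizable $M(G)$ has a comeagre orbit. A group for which $M(G)$ has a
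comeagre orbit is said to have the \emph{generic point property}. This
property is strictly weaker than metrizability of $M(G)$ \cite{Kw}, and it
has a structure theory of its own \cite{Z,BZ}. Basso and Zucker
\cite[Introduction]{BZ} ask how wild the minimal dynamics must be in its
absence.

Metrizability is also the hypothesis under which unique ergodicity is known
to pass to extensions.

\begin{theorem}[{\cite[Theorem 1.2]{JZ1}}]\label{th:JZ}
Let $H$ be a closed normal subgroup of a Polish group $G$, and suppose that
$M(H)$ and $M(G/H)$ are metrizable. If $H$ and $G/H$ are uniquely ergodic,
then so is $G$.
\end{theorem}

The proof in \cite{JZ1} rests on the structure of metrizable universal
minimal flows. It leaves open whether the class of uniquely ergodic Polish
groups is closed under extensions. Behind this lies a second problem: does
unique ergodicity, with no further hypothesis, force the generic point
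property? We solve both.

\begin{theorem}\label{th:ue}
Let $G$ be a Polish group.
\begin{enumerate}
\item If $G$ is uniquely ergodic, then $M(G)$ has a comeagre orbit.
\item If $G$ has a closed normal subgroup $H$ such that $H$ and $G/H$ are
uniquely ergodic, then $G$ is uniquely ergodic.
\end{enumerate}
\end{theorem}

The point is that metrizability of the flow can be replaced by metrizability
of its simplex of invariant measures. To state this precisely we need some
definitions.

Fix a compatible right-invariant metric $d\le1$ on $G$, and put $|g|=d(g,e)$
and $V_r=\{g:|g|<r\}$. A flow $X$ is \emph{maximally highly proximal} (MHP)
if
$$
\overline O\subset\Int\overline{V_rO}
\qquad\text{for every open $O\subset X$ and every $r>0$.}
$$
The flow $M(G)$ is MHP, and so is the Furstenberg boundary of $G$, that is,
its universal minimal strongly proximal flow \cite{Z}.

Call a real function $f$ on $X$, continuous or not, \emph{$\kappa$-Lipschitz}
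if $|f(gx)-f(x)|\le\kappa|g|$ for all $g\in G$ and $x\in X$. Let $L=L(X)$ be
the set of continuous $1$-Lipschitz functions $X\to[0,1]$, and put
$$
\norm{\mu-\nu}=\sup_{f\in L}|\mu(f)-\nu(f)|,\qquad
\partial(x,y)=\sup_{f\in L}|f(x)-f(y)|.
$$
Let $\Eq_\e$ be the union of the open sets of $\partial$-diameter $<\e$. Then
$\Eq=\bigcap_{\e>0}\Eq_\e$ is the set of points at which the family $L$ is
equicontinuous. The metric $\partial$ comes from \cite{BMT,Z}, and in
\cite{Z} the points of $\Eq$ are called compatibility points.

For a Borel probability measure $m$ on $G$ and $\mu\in P(X)$, define $m*\mu$
by $(m*\mu)(f)=\iint f(gx)\,d\mu(x)\,dm(g)$. The measure $\mu$ is
\emph{$m$-stationary} if $m*\mu=\mu$. We write $\cc=2^{\aleph_0}$.

\begin{theorem}\label{th:main}
Let $X$ be a minimal MHP flow of a Polish group $G$. Let $Q\subset P(X)$ be
either the set of $m$-stationary measures for some Borel probability measure
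$m$ on $G$, or, if $G$ is amenable, the set of invariant measures. Then the
following are equivalent:
\begin{enumerate}
\item $\mu(\Eq)=1$ for every $\mu\in Q$;
\item $\norm{\cdot}$ induces the weak$^*$ topology on $Q$;
\item $Q$ is metrizable;
\item $Q$ has fewer than $2^{\cc}$ extreme points.
\end{enumerate}
If these conditions hold, then $X$ has a comeagre orbit.
\end{theorem}

For $m=\delta_e$ we have $Q=P(X)$, and we recover the theorem of \cite{BMT}
together with its version for MHP flows \cite{Z}. The non-uniqueness theorems
of \cite{W,JZ2} also follow (Corollary~\ref{c:lc}). For Polish groups we get
a measure-theoretic answer to the question of Basso and Zucker: without the
generic point property, \emph{every} random walk on $G$ has $2^{\cc}$ extreme
stationary measures on $M(G)$.

Our model is the theorem of Glasner, Megrelishvili and Uspenskij \cite{GMU}
that a compact metric flow has a metrizable enveloping semigroup exactly when
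it is hereditarily almost equicontinuous. Their idea is that metrizability of
a compact space $K$ makes an evaluation map into $C(K)$ a Baire~1 function,
even if only a dense set of elements of $K$ act continuously. In \cite{GMU},
$K$ is the closure of the translations. Here it is the closure of a sequence
of orbit averages, and the evaluation map is defined on a Cantor set of
Lipschitz functions, whose construction is the main step.

Section~\ref{s:pre} contains the tools. In Section~\ref{s:one} we prove
$(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem~\ref{th:main}, and in
Section~\ref{s:two} we prove $(3)\Rightarrow(1)$ and
Theorem~\ref{th:ue}(1). Condition (4) is treated in Section~\ref{s:count}.
Theorem~\ref{th:ue}(2) and further consequences are in Section~\ref{s:appl}.

\section{Topology and averages: prerequisites}\label{s:pre}

\begin{proposition}[{\cite[Proposition 2.4]{GMU}}]\label{p:GMU}
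Let $B$ be a Baire space, $K$ a compact metrizable space and $D$ a dense
subset of $K$. Suppose that $F:B\to C(K)$ is a map for which
$b\mapsto F(b)(y)$ is continuous whenever $y\in D$. Then $F$ is norm
continuous at each point of a dense $G_\delta$-subset of $B$.
\end{proposition}

The reason is that preimages of closed balls are closed and $C(K)$ is
separable, so that $F$ is Baire~1. We also use the fact that a compact
Hausdorff space with a countable network is metrizable
\cite[Theorem 3.1.19]{Eng}.

From here to the end of Section~\ref{s:count}, $G$, $X$ and $Q$ are as in
Theorem~\ref{th:main}. The set $Q$ is nonempty, compact and convex. Note that
$|g^{-1}|=|g|$, $|gh|\le|g|+|h|$ and $d(g,h)=|gh^{-1}|$.

Diameters in $X$ refer to $\partial$, while topological terms refer to the
compact topology. We have $\partial(gx,x)\le|g|$. Since the members of $L$
are continuous, the balls $B(x,r)=\{y:\partial(x,y)\le r\}$ are closed, and a
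set has the same diameter as its closure.

The next two propositions are variations on the constructions of Lipschitz
functions in \cite{BMT,Z}. For $u:X\to[0,1]$ let $u^*(x)=\inf_O\sup_Ou$,
where $O$ runs over the neighborhoods of $x$.

\begin{proposition}\label{p:reg}
If $u:X\to[0,1]$ is lower semicontinuous and $\kappa$-Lipschitz, then $u^*$
is continuous and $\kappa$-Lipschitz. It agrees with $u$ on a comeagre set,
and at every point of continuity of $u$.
\end{proposition}

\begin{proof}
The function $u^*\ge u$ is upper semicontinuous and equals $u$ at the points
of continuity of $u$. It is $\kappa$-Lipschitz because $G$ acts by
homeomorphisms. Suppose that $u^*(x)>t$. Then $x$ lies in the closure of the
open set $A=\{u>t\}$. For every $r>0$ we have $u^*\ge t-\kappa r$ on
$\overline{V_rA}$, which is a neighborhood of $x$ since $X$ is MHP. Thus
$u^*$ is also lower semicontinuous.

For $\e>0$ the set $\{u^*-u\ge\e\}$ is closed. It has empty interior, since
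each nonempty open $O$ contains a point where $u>\sup_Ou-\e$. Hence $u^*=u$
on a comeagre set.
\end{proof}

\begin{proposition}\label{p:bump}
Let $0<r\le1$ and let $O\subset X$ be open.
\begin{enumerate}
\item There is a continuous $(1/r)$-Lipschitz function $b_{O,r}:X\to[0,1]$
which equals $1$ on $O$ and vanishes outside $\overline{V_rO}$.
\item If $\partial(x,y)<r$ for some $y\in O$, then
$x\in\Int\overline{V_rO}$.
\item If $f:X\to[0,1]$ is continuous and $|f(gx)-f(x)|\le\e$ for all
$g\in V_r$ and $x\in X$, then $f$ is uniformly within $\e$ of a member of
$r^{-1}L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The function $u=\sup_{g\in G}(1-|g|/r)^+\,1_{gO}$ is lower semicontinuous
and $(1/r)$-Lipschitz. It equals $1$ on $O$ and $0$ outside $V_rO$. Take
$b_{O,r}=u^*$.

(2) Since $rb_{O,r}\in L$, we have $b_{O,r}(x)>0$. The open set
$\{b_{O,r}>0\}$ is contained in $\overline{V_rO}$.

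(3) The function $u(x)=\sup_{g\in G}(f(gx)-|g|/r)$ is lower semicontinuous
and $(1/r)$-Lipschitz, and $f\le u\le\min(1,f+\e)$. The same inequalities
hold for $u^*$.
\end{proof}

By (3), the linear span of $L$ is dense in $C(X)$. Hence $\norm{\cdot}$ and
$\partial$ define metrics on $P(X)$ and $X$, whose topologies are at least as
fine as the compact ones. Moreover, if $\mu_n,\nu_n\in P(X)$ and
$\norm{\mu_n-\nu_n}\to0$, then the two sequences have the same weak$^*$
cluster points.

Let $U$ be a neighborhood of $e$. Call an open subset $W$ of a $G$-space
\emph{$U$-transitive} if $UO_1\cap O_2\ne\emptyset$ for all nonempty open
$O_1,O_2\subset W$. We use Rosendal's criterion (see \cite[Section 3]{BMT}):
a topologically transitive continuous action of $G$ on a Polish space has a
comeagre orbit if, for every $U$, each nonempty open set contains a nonempty
open $U$-transitive set. The following is due to Zucker \cite{Z}; we give a
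proof in our notation.

\begin{proposition}\label{p:orbit}
If $\Eq\ne\emptyset$, then $X$ has a comeagre orbit.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:bump}(2), an open set of diameter $<r\le1$ is
$V_r$-transitive. Conversely, a $V_r$-transitive open set has diameter
$\le r$: given two of its points and $f\in L$, apply transitivity to
neighborhoods of these points on which $f$ is nearly constant. So $x\in\Eq$
if and only if $x$ has a $U$-transitive open neighborhood for every $U$. If
$W$ is $U$-transitive, then $gW$ is $gUg^{-1}$-transitive. Therefore the
$G_\delta$-set $\Eq$ is invariant, and by minimality it is dense.

On $\Eq$ the metric $\partial$ induces the topology inherited from $X$. The
minimal flow $X$ has a countable dense subset, and $\Eq$ lies in the
$\partial$-closure of that subset. Thus $\Eq$ is a separable metrizable
$G_\delta$-subset of a compact space, so it is Polish. All its orbits are
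dense. Since $\Eq$ is dense and invariant, the trace on $\Eq$ of a
$U$-transitive set is $U$-transitive. Rosendal's criterion gives an orbit
which is comeagre in $\Eq$, and hence in $X$.
\end{proof}

Recall that the greatest ambit $S(G)$ is the compactification of $G$ whose
continuous functions are the bounded $d$-uniformly continuous functions on
$G$. It is a flow under left translations, and its minimal subflows are
copies of $M(G)$. Let $\Lambda$ be the set of $1$-Lipschitz maps
$(G,d)\to[0,1]$, which is compact in the pointwise topology. For $f\in L$ and
$x\in X$, the function $g\mapsto f(gx)$ belongs to $\Lambda$.

\begin{proposition}\label{p:aver}
There are finitely supported probability measures $\alpha_n$ on $G$ such that
\begin{enumerate}
\item[(a)] $\norm{\alpha_n*\mu-\mu}\to0$ for every $\mu\in Q$;
\item[(b)] for every sequence $(x_n)$ in $X$, all cluster points of
$(\alpha_n*\delta_{x_n})$ lie in $Q$.
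\end{enumerate}
\end{proposition}

\begin{proof}
In the stationary case put $\beta_n=\frac1n\sum_{k=1}^nm^{*k}$. Then
$\beta_n*\mu=\mu$ for $\mu\in Q$. The total variation of $m*\beta_n-\beta_n$
is at most $2/n$, and $\nu\mapsto m*\nu$ is weak$^*$ continuous, so (b) holds
for $(\beta_n)$. Since $G$ is separable, there are finitely supported
probability measures $\alpha_n$ with $|\alpha_n(v)-\beta_n(v)|\le1/n$ for all
$v\in\Lambda$. Then $\norm{\alpha_n*\nu-\beta_n*\nu}\le1/n$ for all
$\nu\in P(X)$, and (a) and (b) follow.

In the invariant case (a) is automatic. For (b) we need almost invariant
measures as in \cite{ST}, and we recall how to get them. Let $E\subset G$ be
finite and nonempty. For $h\in G$ define $\Phi_h\in C(E\times\Lambda)$ by
$\Phi_h(g,v)=v(gh)-v(h)$. We claim that $0$ is in the closed convex hull of
the $\Phi_h$. If not, some signed measure $\lambda$ on $E\times\Lambda$
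satisfies $\lambda(\Phi_h)\ge1$ for all $h$. The functions
$v_g(k)=\int_{\{g\}\times\Lambda}v(k)\,d\lambda$ are bounded and Lipschitz on
$G$, and
$$
\sum_{g\in E}\bigl(v_g(gh)-v_g(h)\bigr)\ge1\qquad(h\in G).
$$
This inequality extends to $h\in S(G)$. Integrating it against an invariant
measure gives $0\ge1$, which proves the claim.

Now take finite sets $E_1\subset E_2\subset\cdots$ with dense union. By the
claim we can choose $\alpha_n$ so that
$|\sum_h\alpha_n(h)(v(gh)-v(h))|\le1/n$ for $g\in E_n$ and $v\in\Lambda$. The
measures $\nu_n=\alpha_n*\delta_{x_n}$ then satisfy
$\norm{g\nu_n-\nu_n}\le1/n$ for $g\in E_n$. Their cluster points are
invariant under a dense subset of $G$, hence under $G$.
\end{proof}

We fix such a sequence $(\alpha_n)$ and call it an \emph{averaging sequence}.

\section{Proof of Theorem~\ref{th:main}: Part 1}\label{s:one}

The implication $(2)\Rightarrow(3)$ is trivial, and $(1)\Rightarrow(2)$
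follows from the next proposition. It is a form of Ranga Rao's theorem
\cite{RR} on uniform convergence over equicontinuous families.

\begin{proposition}\label{p:RR}
If $\mu\in P(X)$ and $\mu(\Eq)=1$, then $\norm{\nu-\mu}\to0$ as $\nu\to\mu$
weak$^*$ in $P(X)$.
\end{proposition}

\begin{proof}
Let $\e>0$. Choose a compact $C\subset\Eq_\e$ with $\mu(C)>1-\e$, and cover
it by nonempty open sets $W_1,\dots,W_k$ of diameter $<\e$. Pick
$x_i\in W_i$, and continuous functions $p_i\ge0$ supported in $W_i$ whose sum
$p$ is at most $1$ and equals $1$ on $C$. For every $f\in L$,
$$
\Bigl|f-\sum_if(x_i)p_i\Bigr|\le\e+(1-p).
$$
Suppose that $\sum_i|\nu(p_i)-\mu(p_i)|<\e$. Since $\mu(1-p)<\e$, we have
$\nu(1-p)<2\e$. Hence $|\nu(f)-\mu(f)|\le6\e$ for all $f\in L$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}: Part 2}\label{s:two}

We first build the Cantor set of functions to which Proposition~\ref{p:GMU}
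will be applied. Here $\N=\{1,2,\dots\}$.

\begin{proposition}\label{p:cantor}
Suppose that $\mu(\Eq)<1$ for some $\mu\in Q$. Then there are a number $c>0$,
a sequence $(\nu_n)$ in $P(X)$ with all its cluster points in $Q$, and
continuous functions $f_s:X\to[0,1]$, $s\subset\N$, such that
\begin{enumerate}
\item[(i)] $\nu_n(f_s)$ depends only on $n$ and $s\cap\{1,\dots,n\}$;
\item[(ii)] $\nu_n(f_{s\cup\{n\}})-\nu_n(f_{s\setminus\{n\}})\ge c$ for all
$n$ and $s$;
\item[(iii)] $f_s\le f_t$ if $s\subset t$, and $f_{s_1}+\dots+f_{s_k}\le1$ if
$s_1,\dots,s_k$ are pairwise disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<\e\le1$ such that the closed set $Z=X\setminus\Eq_\e$ has positive
measure. Put $c=\mu(Z)/3$ and $r=\e/20$, and let
$$
R=\{x\in X:\mu(Z\cap B(x,r))>0\}.
$$

\emph{Step 1: $R$ is meagre.}
For $z\in Z$ the closed set $B(z,3r)$ has empty interior. Indeed, suppose
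that it contains a nonempty open set $O$. By Proposition~\ref{p:bump}(2),
$\overline{V_{4r}O}$ is a neighborhood of $z$. Its diameter is at most
$6r+8r<\e$, which contradicts $z\notin\Eq_\e$.

Let $T$ be a maximal subset of $R$ whose points are at mutual distance $>2r$.
The balls $B(t,r)$, $t\in T$, are disjoint and have positive measure, so $T$
is countable. Pick $z_t\in Z\cap B(t,r)$. By maximality,
$$
R\subset\bigcup_{t\in T}B(t,2r)\subset\bigcup_{t\in T}B(z_t,3r),
$$
and the last set is meagre.

\emph{Step 2: if $P\subset X\setminus R$ is finite and $\eta>0$, then there
is an open $O\supset P$ with $\mu(Z\cap\overline{V_rO})<\eta$.}
Taking finite unions, we may assume that $P=\{x\}$. As $O$ runs over the open
neighborhoods of $x$, the compact sets $Z\cap\overline{V_rO}$ form a downward
directed family. If $f\in L$ and $|f-f(x)|\le\gamma$ on $O$, then
$|f-f(x)|\le r+\gamma$ on $\overline{V_rO}$. So the intersection of the
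family lies in the null set $Z\cap B(x,r)$. This null set has an open
neighborhood of measure $<\eta$, and by compactness that neighborhood
contains a member of the family.

\emph{Step 3: the measures.}
We choose inductively indices $j_1<j_2<\cdots$, points $x_n$ and open sets
$O_n$. Write
$$
\nu_n=\alpha_{j_n}*\delta_{x_n},\qquad
\Psi_n=\max_{k\le n}b_{O_k,r},\qquad
w_n=(1-2\Psi_{n-1})^+,
$$
where $\Psi_0=0$. We require that
\begin{equation}\label{e:req}
\nu_n(w_n)>c,\qquad \nu_n(O_n)=1,\qquad
\mu(Z\cap\overline{V_rO_n})<2^{-n}c.
\end{equation}

Suppose that the choices have been made for all $k<n$. The function $w_n$
equals $1$ outside $\bigcup_{k<n}\overline{V_rO_k}$, so
$\mu(w_n)\ge\mu(Z)-c=2c$. Also $(r/2)w_n\in L$. By
Proposition~\ref{p:aver}(a) there is $j_n$, larger than the earlier indices,
with $(\alpha_{j_n}*\mu)(w_n)>c$. This number is the $\mu$-integral of the
continuous function $x\mapsto(\alpha_{j_n}*\delta_x)(w_n)$, which therefore
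exceeds $c$ on a nonempty open set.

By Step 1 and the Baire category theorem, that open set contains a point
$x_n$ such that $gx_n\notin R$ for each of the finitely many $g$ in the
support of $\alpha_{j_n}$. Then $\nu_n(w_n)>c$, and the support of $\nu_n$ is
a finite subset of $X\setminus R$. Step 2 provides $O_n$, and the induction
continues. By Proposition~\ref{p:aver}(b), the cluster points of $(\nu_n)$
lie in $Q$.

\emph{Step 4: the functions.}
Put $\varphi_n=\Psi_n-\Psi_{n-1}$. These functions are continuous,
nonnegative and $(2/r)$-Lipschitz, and $\sum_n\varphi_n\le1$. For
$s\subset\N$ let $u_s=\sup_{n\in s}\varphi_n$, with $u_\emptyset=0$. Then
$u_s$ is lower semicontinuous and $(2/r)$-Lipschitz. By
Proposition~\ref{p:reg}, the function $f_s=u_s^*$ is continuous.

On $O_n$ we have $\Psi_k=1$ for $k\ge n$. Thus, on $O_n$,
$$
\varphi_k\le\Psi_{n-1}\quad(k<n),\qquad
\varphi_n=1-\Psi_{n-1},\qquad
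\varphi_k=0\quad(k>n).
$$
In particular $u_s$ coincides on the open set $O_n$ with the continuous
function $u_{s\cap\{1,\dots,n\}}$, and so does $f_s$. As $\nu_n(O_n)=1$, this
proves (i). The same formulas give
$$
f_{s\cup\{n\}}-f_{s\setminus\{n\}}\ge(1-2\Psi_{n-1})^+=w_n
\quad\text{on }O_n,
$$
so (ii) follows from \eqref{e:req}.

Monotonicity in (iii) is clear. For disjoint $s_1,\dots,s_k$ we have
$\sum_iu_{s_i}\le\sum_n\varphi_n\le1$. By Proposition~\ref{p:reg}, the
inequality $\sum_if_{s_i}\le1$ holds on a comeagre set, and by continuity it
holds everywhere.
\end{proof}

We now prove $(3)\Rightarrow(1)$. Suppose that $Q$ is metrizable and that (1)
fails, and take $c$, $\nu_n$ and $f_s$ from Proposition~\ref{p:cantor}. Let
$K$ be the closure in $P(X)$ of $D=\{\nu_n:n\in\N\}$. Since
$K\subset Q\cup D$, the compact space $K$ has a countable network, so it is
metrizable. Regard the subsets of $\N$ as points of the Cantor space $2^\N$,
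and consider the evaluation map
$$
F:2^\N\to C(K),\qquad F(s)(\nu)=\nu(f_s).
$$
By (i), the function $s\mapsto F(s)(\nu)$ is continuous for each $\nu\in D$.
Proposition~\ref{p:GMU} yields a point $s$ at which $F$ is norm continuous.
But the sets $s\triangle\{n\}$ converge to $s$, while
$\Vert F(s\triangle\{n\})-F(s)\Vert_\infty\ge c$ by (ii). This is a
contradiction.

So (1), (2) and (3) are equivalent. Since $Q\ne\emptyset$, they imply that
$\Eq\ne\emptyset$, and then $X$ has a comeagre orbit by
Proposition~\ref{p:orbit}. If $G$ is uniquely ergodic, then it is amenable
and the set of invariant measures on $M(G)$ is a single point. This proves
Theorem~\ref{th:ue}(1).

\section{The implication $(4)\Rightarrow(1)$ in Theorem~\ref{th:main}}
\label{s:count}

A compact metrizable space has at most $\cc$ points, so (3) implies (4). To
complete the proof we assume that (1) fails and count extreme points. This
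also gives a second way to deduce $(3)\Rightarrow(1)$ from
Proposition~\ref{p:cantor}. Counting invariant means by ultrafilters is a
classical device for discrete groups; compare \cite{Chou}.

Keep the notation of Proposition~\ref{p:cantor}. For a free ultrafilter $p$
on $\N$ put
$$
\Theta_p(\lambda)=\inf_{s\in p}\lambda(f_s)\qquad(\lambda\in Q).
$$
By (iii), $\Theta_p$ is the limit of a decreasing net of continuous affine
functions. It is therefore affine and upper semicontinuous. By (ii) we have
$\nu_n(f_s)\ge c$ whenever $n\in s$, so $\Theta_p\ge c$ at the point
$\lim_{n\to p}\nu_n$ of $Q$. Bauer's maximum principle gives an extreme point
$\mu_p$ of $Q$ with $\Theta_p(\mu_p)\ge c$.

Distinct ultrafilters $p_1,\dots,p_k$ contain pairwise disjoint sets, so
$\sum_i\Theta_{p_i}\le1$ by (iii). Hence each fiber of the map
$p\mapsto\mu_p$ has at most $1/c$ elements. There are $2^{\cc}$ free
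ultrafilters on $\N$, so $Q$ has at least $2^{\cc}$ extreme points. This
proves Theorem~\ref{th:main}.

The number is exactly $2^{\cc}$: since $X$ is separable, $C(X)$ has
cardinality $\cc$, and so $P(X)$ has cardinality at most $2^{\cc}$.

\section{Applications and remarks}\label{s:appl}

\subsection{Uniformity of unique ergodicity}

In a uniquely ergodic flow, the averages of each single continuous function
converge uniformly in the starting point. For a uniquely ergodic group, the
convergence is uniform over all of $L$ as well.

\begin{theorem}\label{th:unif}
Let $G$ be a uniquely ergodic Polish group, $\mu$ the invariant measure on
$M(G)$, and $(\alpha_n)$ an averaging sequence for $Q=\{\mu\}$. Then
$$
\sup_{x\in M(G)}\norm{\alpha_n*\delta_x-\mu}\to0.
$$
\end{theorem}

\begin{proof}
For every sequence $(x_n)$ the measures $\alpha_n*\delta_{x_n}$ converge
weak$^*$ to $\mu$, by Proposition~\ref{p:aver}(b). Theorem~\ref{th:main}
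gives $\mu(\Eq)=1$, so they converge in norm by Proposition~\ref{p:RR}.
\end{proof}

For certain automorphism groups with metrizable universal minimal flow,
unique ergodicity was characterized in \cite{AKL} by a quantitative ordering
property. We obtain a criterion of Ramsey type for all amenable Polish
groups. With $\alpha=\delta_e$ it becomes the usual criterion for extreme
amenability \cite{P}.

\begin{corollary}
An amenable Polish group $G$ is uniquely ergodic if and only if for every
$\e>0$ there is a finitely supported probability measure $\alpha$ on $G$ with
the following property: for each $v\in\Lambda$ and each finite $E\subset G$
there is $k\in G$ such that the function $g\mapsto\sum_h\alpha(h)v(hgk)$ has
oscillation $<\e$ on $E$.
\end{corollary}

\begin{proof}
Regard $M=M(G)$ as a subflow of $S(G)$. Suppose that $G$ is uniquely ergodic,
and take $\alpha=\alpha_n$ with the supremum in Theorem~\ref{th:unif} less
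than $\e/3$. Each $v\in\Lambda$ extends to $S(G)$, and the extension
restricts to a member of $L(M)$. Fix $x\in M$. All the numbers
$\sum_h\alpha(h)v(hgx)$, $g\in G$, are within $\e/3$ of $\mu(v)$. It remains
to take $k\in G$ close enough to $x$.

Conversely, let $\alpha$ have the stated property and let $f\in L(M)$. Put
$f'(x)=\sum_h\alpha(h)f(hx)$. By minimality there is a finite $E\subset G$
such that, for every $y\in M$, the set $Ey$ meets both $\{f'>\max f'-\e\}$
and $\{f'<\min f'+\e\}$. Apply the property to $E$ and $v(g)=f(gx)$, where
$x\in M$ is fixed. We get $\max f'-\min f'<3\e$. An invariant measure gives
$f$ and $f'$ the same integral, so any two invariant measures differ by less
than $3\e$ on $f$. As $\e$ and $f$ are arbitrary, they coincide.
\end{proof}

\subsection{Group extensions}

Let $H$ be a closed normal subgroup of a Polish group $G$, and let $X$ be a
minimal $G$-flow, not necessarily MHP. The $H$-invariant continuous functions
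on $X$ form a closed $G$-invariant algebra. It defines a factor
$\pi:X\to Y$, and $Y$ is a minimal $G/H$-flow.

\begin{theorem}\label{th:ext}
If $H$ is uniquely ergodic, then $\pi$ induces a bijection from the set of
$H$-invariant measures on $X$ onto $P(Y)$. Under this bijection, the
$G$-invariant measures on $X$ correspond to the $G/H$-invariant measures on
$Y$.
\end{theorem}

\begin{proof}
Let $A$ be the union of the minimal $H$-subflows of $X$. As observed in
\cite{JZ1}, the set $A$ is $G$-invariant because $H$ is normal, and so it is
dense. Apply Theorem~\ref{th:unif} to $H$. Let $\mu$ be the invariant measure
on $M(H)$, let $(\alpha_n)$ be the averaging sequence, and let $\eta_n\to0$
be the suprema in that theorem. For $f\in C(X)$ put
$$
T_nf(x)=\sum_{h\in H}\alpha_n(h)f(hx).
$$

We claim that $T_nf$ converges uniformly on $X$. We may assume that
$0\le f\le1$. Given $\e>0$, choose $0<r\le1$ such that $|f(hx)-f(x)|\le\e$
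for all $x\in X$ and all $h\in H$ with $|h|<r$. Let $Z$ be a minimal
$H$-subflow of $X$, and let $\theta:M(H)\to Z$ be a factor map. Then
$\mu_Z=\theta_*\mu$ is the unique $H$-invariant measure on $Z$. By
Proposition~\ref{p:bump}(3), the function $f\circ\theta$ is within $\e$ of a
member of $r^{-1}L(M(H))$. Therefore
\begin{equation}\label{e:unif}
|T_nf(z)-\mu_Z(f)|\le2\e+\eta_n/r\qquad(z\in Z).
\end{equation}
The right side does not depend on $Z$. So $(T_nf)$ is uniformly Cauchy on
$A$, and hence on $X$. This proves the claim.

Let $Tf\in C(X)$ be the limit. By \eqref{e:unif}, $Tf$ takes the constant
value $\mu_Z(f)$ on each minimal $H$-subflow $Z$. Since $A$ is dense, it
follows that
$$
(Tf)\circ h=Tf=T(f\circ h)\qquad(h\in H).
$$
Identify $C(Y)$ with the algebra of $H$-invariant functions in $C(X)$. Then
$T$ is a positive linear map $C(X)\to C(Y)$ which is the identity on $C(Y)$.

If $\lambda\in P(X)$ is $H$-invariant, then $\lambda(f)=\lambda(T_nf)$ for
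all $n$, so $\lambda(f)=\lambda(Tf)$. Thus $\lambda$ is determined by
$\pi_*\lambda$. Conversely, for $\nu\in P(Y)$ the functional
$f\mapsto\nu(Tf)$ is an $H$-invariant measure on $X$ with image $\nu$. This
gives the bijection. Finally, $G$ acts on the set of $H$-invariant measures
because $H$ is normal, and $\pi_*$ commutes with the action. So $\pi_*$
matches the $G$-fixed points on the two sides.
\end{proof}

If $G/H$ is also uniquely ergodic, then $Y$ has exactly one invariant
measure, and hence so does $X$. As $X$ was an arbitrary minimal $G$-flow,
this proves Theorem~\ref{th:ue}(2).

\subsection{Groups with an invariant metric}

For groups with a compatible two-sided invariant metric, in particular for
abelian groups, unique ergodicity can be characterized completely.

\begin{corollary}\label{c:sin}
For a Polish group $G$ with a compatible two-sided invariant metric, the
following are equivalent:
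\begin{enumerate}
\item $G$ is uniquely ergodic;
\item $G$ is amenable and $M(G)$ has fewer than $2^{\cc}$ extreme invariant
measures;
\item $M(G)$ is metrizable;
\item $M(G)$ is equicontinuous.
\end{enumerate}
\end{corollary}

\begin{proof}
A minimal equicontinuous flow is a homogeneous space of a compact group in
which $G$ has dense image, so it has a unique invariant measure. Thus
$(4)\Rightarrow(1)\Rightarrow(2)$.

Take $d$ two-sided invariant and $X=M(G)$. By Theorem~\ref{th:main}, each of
(2) and (3) implies $\Eq\ne\emptyset$; for (3) use $m=\delta_e$. Since
$|ghg^{-1}|=|h|$, the family $L$ is invariant under translations, so
$\partial$ is $G$-invariant. Each $\Eq_\e$ is then a nonempty open invariant
set, and equals $X$ by minimality. Hence $\partial$ is a compatible invariant
metric on $X$, which gives both (3) and (4).
\end{proof}

The last step is the familiar argument that minimal non-sensitive flows are
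equicontinuous; see \cite[Section 1]{GMU}.

\subsection{Locally compact groups}

\begin{corollary}\label{c:lc}
Let $G$ be a locally compact Polish group, and let $X$ and $Q$ be as in
Theorem~\ref{th:main}. Then either $G$ acts transitively on $X$, or $Q$ has
$2^{\cc}$ extreme points. If $G$ is not compact and $X=M(G)$, the second
alternative holds.
\end{corollary}

\begin{proof}
If the second alternative fails, then $X$ has a comeagre orbit. This orbit is
$\sigma$-compact, so it has an interior point. It is therefore open, and by
minimality it equals $X$. By Veech's theorem \cite{V}, $G$ acts freely on
$M(G)$. If this action is also transitive, the orbit map $G\to M(G)$ is a
homeomorphism by the open mapping theorem, and $G$ is compact.
\end{proof}

\begin{remarks}
(1) Corollary~\ref{c:lc} applies to the Furstenberg boundary. If some random
walk on a locally compact Polish group has a unique stationary measure on
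this boundary, then the boundary is a homogeneous space, as it is for
connected semisimple Lie groups. For unique stationarity in the discrete
case, compare \cite{HK}.

(2) The homeomorphism group of the Hilbert cube does not have the generic
point property \cite{GTZ}. So every random walk on it has $2^{\cc}$ extreme
stationary measures on the universal minimal flow.

(3) Theorem~\ref{th:ue}(1) gives a comeagre orbit. We assert metrizability of
$M(G)$ only in the setting of Corollary~\ref{c:sin}. Also, our answer to the
question of Basso and Zucker concerns measures and Polish groups. It says
nothing about other forms of wildness, such as the structure of the
automorphism group of $M(G)$.
\end{remarks}

\end{document}
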